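# Approximation Algorithms for Metric Multi-Depot TSP below 3/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Multi-Depot TSP, the clients of a metric space have to be covered by closed tours, each of which contains a depot. With arbitrarily many depots, the best published approximation ratio is $1+1/\sqrt2\approx1.707$. A ratio of $3/2$ was known in time exponential in the number of depots and, by recent work of Dahlmeier, Luqué, Pabst and Vargas Koch, for graphic metrics.

We give a deterministic algorithm with ratio strictly below $3/2$ for every metric and every number of depots. It runs in quasi-polynomial time in general, and in polynomial time if the aspect ratio is bounded. In particular, a $3/2$-approximation is not NP-hard unless NP has quasi-polynomial time algorithms. The main tool is a polynomial-time rounding theorem for fractional solutions in which missing connectivity is made up for by nested layers of tours.

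## 1 Introduction

Multi-Depot TSP is the traveling salesperson problem for vehicles that are stationed at several locations and have to return to where they started.

**Multi-Depot TSP**

- **Input:** A set $C$ of clients, a non-empty set $D$ of depots, and a metric $c$ on the $n$ points of $C\cup D$.
- **Find:** A cheapest multi-edge set in which all degrees are even and every client is connected to a depot.

By shortcutting, a solution consists of *tours*, that is, cycles through one depot and some clients. A tour with one client consists of two parallel edges.

For a single depot, the Christofides–Serdyukov algorithm [8, 20] adds an $\mathrm{odd}(F)$-join to a minimum spanning tree $F$. Half of an optimal tour pays for the join, which gives the ratio $3/2$. With several depots, an optimal solution may avoid a cut that $F$ crosses an odd number of times, and this argument fails.

The central question about the problem is whether $3/2$ can be reached nevertheless. Table 1 shows that all previous algorithms that approach this ratio in general metrics are exponential in $|D|$, which may be linear in $n$. Dahlmeier, Luqué, Pabst and Vargas Koch [9] avoid this dependence in graphic metrics, by a counting argument that needs unit edge costs.

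| Metric | Reference | Ratio | Running time |
|---|---|---|---|
| general | Xu, Rodrigues [22] | $3/2$ | $n^{O(\lvert D\rvert)}$ |
| general | Xu, Xu, Rodrigues [23] | $2-1/\lvert D\rvert$ | polynomial |
| general | Deppert, Kaul, Mnich [10] | $3/2+\varepsilon$ | $2^{O(\lvert D\rvert\log\lvert D\rvert)}n^{O(1)}$ |
| general | Zhao, Su, Xiao [25] | $<3/2$ | $2^{O(\lvert D\rvert)}n^{O(1)}$ |
| general | Zhao, Liu, Xiao [24] | $1+1/\sqrt2$ | polynomial |
| graphic | Dahlmeier et al. [9] | $3/2$ | polynomial |
| general | **This work** | $\mathbf{<3/2}$ | **quasi-polynomial** |
| bounded aspect ratio | **This work** | $\mathbf{<3/2}$ | **polynomial** |

*Table 1: Approximation algorithms for Multi-Depot TSP, for fixed $\varepsilon>0$.*

Our main result holds without any restriction on the metric or the depots.

**Theorem 1.** *There is a deterministic $(\frac32-10^{-111})$-approximation algorithm for Multi-Depot TSP that runs in time $2^{(\log n)^{O(1)}}$ times a polynomial in the input size.*

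The small gain over $3/2$ comes from the TSP algorithm of Karlin, Klein and Oveis Gharan [14]. Without it, our proof gives $3/2+\varepsilon$. A substantially better ratio would improve on what is known for TSP itself.

The idea is to describe a fractional solution by a vector $y$, which connects each client $v$ to a root to some extent $\lambda_v$, together with nested layers of actual tours, which cover $v$ to the extent $1-\lambda_v$. We sample a tree from $y$ and serve the clients that it misses by tours from the layers.

The vector $y$ alone is too small for parity correction. We supply half of the missing capacity by tours of the layers and the other half by tree edges. The tree edges are paid for by the sampled tours: inside such a tour the join does not need $y$, and whenever the join enters the tour, one more of its edges can be dropped. In expectation, these savings exactly cancel the cost of the tree edges.

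The rounding takes polynomial time. To find the layers, we have to optimize exactly over the vertex sets that are poorly connected to the root. These sets have constant size if the aspect ratio is bounded.

**Theorem 2.** *If all distances between distinct points lie in $[1,W]$, where $W\ge2$, the same ratio can be achieved in time $W^{O(W)}$ times a polynomial in the input size.*

For Theorem 1, we split an arbitrary instance into pieces in which these sets have polylogarithmic treewidth. We do not obtain polynomial time for general metrics, and this remains open.

### 1.1 Related Work

Our rounding draws on work on Prize-Collecting TSP. Sampling trees from a fractional solution, and adding copies of tree edges to a fractional join, go back to Blauth and Nägele [7] and Blauth, Klein and Nägele [6]. Alimi [1] recently went below $3/2$ for that problem with a join that earns discounts for visiting vertices outside the tree. We use discounts in a similar spirit, and Section 2.4 follows Alimi's combination with threshold rounding. These results do not apply directly, since the cost of serving omitted clients is not a sum of penalties.

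Deleting tree edges and reconnecting by doubled edges is due to Sebő and van Zuylen [19]. Our vertex gadget is close to those of Mömke and Svensson [16] and of Gupta, Sohrabi and Tunçel [13]. Our bottleneck values resemble the labels in [24]. Splitting off dense balls is an idea of Bartal, Gottlieb and Krauthgamer [3] for TSP in doubling metrics. For standard facts on joins, see [21].

## 2 A 3/2-Rounding of Layered Solutions

### 2.1 Layered Solutions

Fix a depot $r$, the *root*. For a non-negative vector $y$ on the pairs of $C\cup\{r\}$ and a client $v$, let
$$\lambda_v=\min\Big\{1,\ \min_{v\in Z\subseteq C}y(\delta(Z))\Big\}.$$
A set $S\subseteq C$ is *tight* with *center* $u\in S$ if $y(\delta(S))=\lambda_u<1$.

**Definition 3** (layered solution). A layered solution consists of such a vector $y$ and finitely many *layers*. A layer $\ell$ has a tight set $S_\ell$, an interval $I_\ell=(\theta_\ell-w_\ell,\theta_\ell]$ with $w_\ell>0$, and a family $\mathcal T_\ell$ of tours whose client sets partition $S_\ell$. We require:

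1. For each client $v$, the intervals of the layers with $v\in S_\ell$ partition $(\lambda_v,1]$.
2. If the sets of two layers intersect, the set of the layer with the higher interval contains the other set.

We write $p_\ell=y(\delta(S_\ell))$. The *value* of the layered solution is $2c(y)+\sum_\ell w_\ell\,c(\mathcal T_\ell)$.

Let $\alpha=\frac32-6\cdot10^{-111}$. This section proves the following theorem.

**Theorem 4.** *Given a layered solution, we can compute in deterministic polynomial time a feasible solution of cost at most*
$$3c(y)+\sum_\ell w_\ell\Big(1+\frac{p_\ell}2\Big)c(\mathcal T_\ell),\tag{1}$$
*which is at most $\frac32$ times its value. We can also compute one of cost at most $\alpha$ times its value.*

### 2.2 Description of the Algorithm

**Sampling.** Replace each pair $uv$ by two opposite arcs of capacity $y_{uv}$. This digraph is Eulerian. By Bang-Jensen, Frank and Jackson [2] and Post and Swamy [17], we can therefore compute in polynomial time a distribution over arborescences $F$ rooted at $r$ with the following properties. Each arc $(u,v)$ is used with probability at most $y_{uv}$, and each client $v$ lies in the vertex set $V_F$ of $F$ with probability at least $\lambda_v$.

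A layer is *reached* if its set meets $V_F$.

**Lemma 5.** *Each layer $\ell$ is reached with probability $p_\ell$. Together with $F$, we can choose layers such that each layer $\ell$ is chosen with probability $w_\ell$ and the chosen sets always partition $C\setminus V_F$. In particular, $\Pr[v\notin V_F]=1-\lambda_v$.*

*Proof.* In expectation at most $p_\ell$ arcs of $F$ enter $S_\ell$, while its center lies in $V_F$ with probability at least $p_\ell$. This proves the first claim.

We define the choices in order of decreasing $\theta_\ell$. A layer will be chosen only if it is not reached and no earlier layer meeting its set is chosen. The earlier layers that meet $S_\ell$ contain $S_\ell$, and their intervals partition $(\theta_\ell,1]$. Thus one of them is chosen with probability $1-\theta_\ell$, and in that case $\ell$ is not reached.

The event in which $\ell$ may be chosen therefore has probability $(1-p_\ell)-(1-\theta_\ell)=\theta_\ell-p_\ell$. By the first condition of Definition 3, applied to the center, this is at least $w_\ell$. We choose $\ell$ on a sub-event of probability $w_\ell$.

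The chosen sets are disjoint and avoid $V_F$. They cover $v$ with probability $1-\lambda_v\ge\Pr[v\notin V_F]$, so they cover $v$ whenever $v\notin V_F$. ∎

Each layer requires splitting at most one outcome into two. Hence there are polynomially many outcomes, and the algorithm tries all of them. Fix one, and call the tours of the chosen layers the *chosen tours*.

**Parity correction.** For a client $v$, let $\beta(v)$ be the least number such that edges of cost at most $\beta(v)$ connect $v$ to a depot. For a tour $Q$, let $\mathrm{top}(Q)$ be the cost of its longest edge. Define
$$\hat c(u,v)=\min\{c(uv),\beta(v)\},\qquad \tau(Q)=\tfrac14c(Q)-\tfrac12\mathrm{top}(Q).$$
The triangle inequality gives $\tau(Q)\ge0$. Moreover, $\beta(v)\le\mathrm{top}(Q)$ for every client $v$ of $Q$.

We build an auxiliary multigraph $H$. Its vertices are $V_F$ and, for each chosen tour $Q$, two vertices $q$ and $q^*$. The *image* of a client of $Q$ is $q$, and a vertex of $V_F$ is its own image. There are four types of edges.

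- **Ordinary edges.** For each pair $uv$ in $C\cup\{r\}$ that is not inside one chosen tour, join the images of $u$ and $v$. The cost is $c(uv)$ plus a toll of $\tau(Q)$ for each end in a chosen tour $Q$.
- **Discounted edges.** For each such ordered pair $(u,v)$ with $v$ in a chosen tour $Q$, join the image of $u$ to $q^*$. The cost is that of the ordinary edge minus $\hat c(u,v)$.
- **Slack edges.** Join $q$ and $q^*$ at cost $0$.
- **Tree edges.** For each arc $(u,v)\in F$, join $u$ and $v$ at cost $\hat c(u,v)$.

All costs are non-negative. Let $T$ consist of $\mathrm{odd}(F)$ and all vertices $q$ and $q^*$. We compute a cheapest $T$-join $J$ in $H$ among those with degree one at every $q^*$. The degree condition is enforced by adding a large constant to the edges at these vertices. Finally, we turn $J$ into a solution by the next lemma.

### 2.3 Analysis

**Lemma 6.** *From $J$ we can compute a feasible solution of cost at most $c(F)+\mathrm{cost}(J)+\sum_{Q\text{ chosen}}c(Q)$.*

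*Proof.* Identify each $q^*$ with $q$. The resulting vertex has even degree in $J$. Direct each discounted edge $(u,v)$ of $J$ towards the tour of $v$. Every tour has at most one incoming edge. Delete all directed cycles from $J$, which preserves parities and does not increase the cost.

Start with $F$, and add $uv$ for every remaining ordinary or discounted edge of $J$. For a tree edge $(u,v)$ of $J$, double the arc if $c(uv)\le\beta(v)$, and delete it otherwise. Now all vertices of $V_F$ have even degree, and each chosen tour contains an even number of odd-degree clients.

Consider a chosen tour $Q$. If no ordinary or discounted edge of $J$ meets it, add $Q$. Otherwise $J$ pays tolls of at least $2\tau(Q)$ for it, and we add $Q$ without its longest edge. If a discounted edge enters $Q$ at $v$, we drop a second edge. Both paths in $Q$ from $v$ to the depot contain an edge of cost at least $\beta(v)$, and we drop such an edge from the path that is still intact.

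We then correct the parities on $Q$. Every even subset of a cycle has two complementary joins in that cycle, so this costs at most $c(Q)/2$. Altogether we pay at most
$$\tfrac32c(Q)-\mathrm{top}(Q)=c(Q)+2\tau(Q)$$
for $Q$. If a discount was taken, we pay at least $\beta(v)\ge\hat c(u,v)$ less.

All degrees are now even. A client of a chosen tour is connected to the depot of that tour or to its incoming discounted edge. These edges form no directed cycle, so every client is connected to a depot or to $V_F$. Hence every component without a depot contains the head $v$ of a deleted arc of $F$.

Connect these components to the depots by a cheapest forest. For every $s$, Kruskal's algorithm uses at most as many edges of cost above $s$ as there are such heads with $\beta(v)>s$. So the forest costs at most $\sum\beta(v)$, and we add it twice. Each deleted arc thus contributes at most $2\beta(v)-c(uv)<\beta(v)=\hat c(u,v)$. ∎

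To bound $\mathrm{cost}(J)$, we first reduce $y$ so that few tolls are paid.

**Lemma 7.** *There is a vector $0\le y'\le y$ that vanishes on pairs inside chosen tours and has the following properties.*

1. *The clients of each tour $Q$ of a chosen layer $\ell$ have total $y'$-degree $d_Q\le p_\ell$.*
2. *If $Z\subseteq C$ splits no chosen tour and $v\in Z\cap V_F$, then $y'(\delta(Z))\ge\lambda_v$.*

*Proof.* Scale $y$ to an Eulerian multigraph and contract every chosen set. By Lovász's theorem [15], a vertex of an Eulerian multigraph can be split off completely without changing the edge connectivity between any two other vertices. Split off all contracted vertices and scale back. This gives a weighted packing of paths with ends in $V_F$ in the contracted graph. If $Z\subseteq C$ contains $v\in V_F$, the paths with exactly one end in $Z$ have weight at least $\lambda_v$. The paths through the contracted set $S_\ell$ have weight at most $p_\ell/2$.

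Since $S_\ell$ is a minimum cut between its center and $r$, Menger's theorem links all edge copies in $\delta(S_\ell)$ to the center by edge-disjoint paths inside $S_\ell$. Replace each passage through $S_\ell$ by the two paths belonging to its entering and leaving edge. Then contract the client sets of the chosen tours and shorten each walk to a simple path.

Let $y'$ be the resulting load. Every path contributes at most twice its weight to $d_Q$, and both properties follow. ∎

**Lemma 8.** *It holds that*
$$\begin{aligned}\mathrm{cost}(J)\le{}&c(y)-\tfrac12\sum_{v\in C\setminus V_F}\sum_u y_{uv}\,\hat c(u,v)+\tfrac12\sum_{(u,v)\in F}(1-\lambda_v)\,\hat c(u,v)\\&+\sum_{\ell\text{ chosen}}p_\ell\sum_{Q\in\mathcal T_\ell}\tau(Q)+\sum_{\ell\text{ reached}}w_\ell\sum_{Q\in\mathcal T_\ell}\big(\tfrac14c(Q)+\tfrac12\mathrm{top}(Q)\big).\end{aligned}$$

*Proof.* Order $V_F$ so that parents precede their children. We define a vector $z$ on $H$ as a sum of three parts.

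- **(a)** For each pair $uv$ and each of its ends that lies in a chosen tour, put $y'_{uv}/2$ on the edge discounted at that end. Put the rest of $y'_{uv}$ on the ordinary edge. Put $1-d_Q/2$ on the slack edge of $Q$.
- **(b)** Put $(1-\lambda_v)/2$ on the tree edge entering $v$.
- **(c)** For each reached layer $\ell$ and each $Q\in\mathcal T_\ell$ with a client in $V_F$, shortcut $Q$ to its clients in $V_F$. Put $w_\ell/4$ on every edge of this cycle, and $w_\ell/2$ on the tree edge entering the earliest of these clients.

We claim that $z(\delta(Z))\ge1$ for every vertex set $Z\not\ni r$ of $H$ with $|Z\cap T|$ odd. Slack edges have value at least $1/2$, so this holds if $Z$ separates two pairs $\{q,q^*\}$.

Suppose that $Z$ separates exactly one pair. Every $y'$-edge at $Q$ has half of its value attached to $q$ and half to $q^*$. Its other end lies on a single side of the cut, so one of the halves crosses. This contributes $d_Q/2$, and the slack edge contributes the rest.

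If $Z$ separates no pair, it meets $V_F$. Let $v$ be the earliest vertex of $Z\cap V_F$, so the tree edge entering $v$ crosses the cut. Part (a) contributes at least $\lambda_v$ by Lemma 7, and part (b) contributes at least $(1-\lambda_v)/2$.

Every layer $\ell$ containing $v$ is reached. Consider its shortcut cycle through $v$. Either this cycle crosses the cut at least twice, or it lies in $Z$ and $v$ is its earliest client. In both cases the layer contributes at least $w_\ell/2$. These contributions sum to $(1-\lambda_v)/2$, which proves the claim.

By the theorem of Edmonds and Johnson [11], $z$ dominates a convex combination of $T$-joins. Since $z(\delta(q^*))=1$, all of them have degree one at $q^*$. Hence $\mathrm{cost}(J)\le\mathrm{cost}(z)$.

Apart from tolls, one unit of $y'_{uv}$ in (a) costs $c(uv)$ minus half the discount at each end outside $V_F$. This coefficient is non-negative, so we may replace $y'$ by $y$. This gives the first two terms of the bound. The remaining three terms bound part (b), the tolls and part (c). ∎

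*Proof of the bound (1).* Take expectations in Lemma 8, using Lemma 5. The second term has expectation
$$-\tfrac12\sum_{v\in C}\sum_u(1-\lambda_v)\,y_{uv}\,\hat c(u,v).$$
The expectation of the third term is at most the negative of this. In the last two terms, each layer gets the factor $w_\ell p_\ell$, and $\mathrm{top}(Q)$ cancels. Hence
$$\mathbb E[\mathrm{cost}(J)]\le c(y)+\tfrac12\sum_\ell w_\ell\,p_\ell\,c(\mathcal T_\ell).$$
Moreover, $\mathbb E[c(F)]\le2c(y)$, and the chosen tours have expected cost $\sum_\ell w_\ell c(\mathcal T_\ell)$. By Lemma 6, the best outcome satisfies (1). ∎

### 2.4 A Second Candidate Solution

Let $\eta=10^{-36}/6$. There is a deterministic polynomial-time algorithm that finds a TSP tour of cost at most $\frac32-6\eta$ times the value of the subtour relaxation [14].

*Proof of Theorem 4.* It remains to obtain the factor $\alpha$. Write $A=2c(y)$ and $B=\sum_\ell w_\ell c(\mathcal T_\ell)$. Let $B'$ be the part of $B$ from layers with $p_\ell\le1-\eta$. By (1), the first candidate costs at most $\frac32(A+B)-\frac\eta2B'$.

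Draw $\theta$ uniformly from $(1-2\eta,1-\eta]$. The tours of the layers with $\theta\in I_\ell$ serve all clients with $\lambda_v<\theta$. These layers have $p_\ell<\theta$, so the expected cost of their tours is at most $B'/\eta$.

The vector $2y/\theta$ has connectivity at least $2$ between any two vertices among $r$ and the other clients. By the parsimonious property [12], the subtour relaxation on these vertices has value at most $A/\theta$. We serve them by one tour of cost at most $(\frac32-6\eta)A/(1-2\eta)\le(\frac32-3\eta)A$. Only polynomially many values of $\theta$ have to be tried.

Give this second candidate the weight $\eta^2/2$ and the first the remaining weight. The weighted average of their costs is at most
$$\tfrac32(A+B)-\tfrac{\eta^2}2\Big(3\eta A+\tfrac32B-\tfrac\eta2B'\Big)\le\Big(\tfrac32-\tfrac32\eta^3\Big)(A+B)\le\alpha(A+B).\qquad∎$$

## 3 A Better-than-3/2 Approximation for Bounded Aspect Ratio

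This section shows how to compute a layered solution, in a form that Section 4 will also use.

### 3.1 Routing Graphs and States

A *routing graph* $G$ has vertex set $C$ and two kinds of edges. A *direct edge* $uv$ has length at least $c(uv)$. A *depot edge* $uv$, possibly a loop, has length $\min_{d\in D}(c(ud)+c(dv))$.

For $S\subseteq C$, let $E_S$ be the set of edges with an end in $S$. A *state* of $S$ is a multi-edge set $\omega\in\{0,1,2\}^{E_S}$ with two properties. Every vertex of $S$ has even degree. Every component that meets $S$ contains a depot edge or an edge leaving $S$.

A state is *closed* if none of its edges leaves $S$. A closed state can be shortcut to tours whose client sets partition $S$. Any other state has at least two edges leaving $S$, by parity. Restricting a state of $S$ to $E_{S'}$, for $S'\subseteq S$, gives a state of $S'$. We write $\mathrm{OPT}(G)$ for the least length of a state of $C$.

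**Proposition 9.** *Let $G$ be a routing graph, $r\in D$, $g\in\mathbb Q_{\ge0}^C$ and $k\ge2$. Suppose that $G[S]$ has treewidth at most $k$ whenever $g(S)<1$. Then, in time $k^{O(k)}$ times a polynomial, we can compute a feasible solution of cost at most*
$$\alpha\Big(\mathrm{OPT}(G)+2\sum_{v\in C}g_v\,c(rv)\Big).$$

A vector $x\ge0$ on the edges of $G$ defines a vector $y$ as follows. For clients $u\ne v$, let $y_{uv}$ be half the total $x$-value between $u$ and $v$, and let $y_{rv}=g_v$.

If $\lambda_v<1$, let $M(v)$ be the inclusion-minimal tight set with center $v$. Submodularity of the cut function shows that $M(v)$ is unique and is contained in every tight set containing $v$. If $v\notin M(v')$ and $v'\notin M(v)$, posimodularity shows that the two sets are disjoint. So the sets $M(v)$ form a laminar family.

We call $x$ *consistent* if, for every maximal member $S$ of this family, the restriction of $x$ to $E_S$ is a convex combination of states of $S$.

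### 3.2 Constructing the Layers

**Lemma 10.** *Given a consistent $x$ and these convex combinations, we can compute in polynomial time a layered solution of value at most $\mathrm{length}(x)+2\sum_vg_vc(rv)$.*

*Proof.* We repeatedly subtract closed states from $x$ and record them as layers. The symbols $y$, $\lambda$ and $M$ refer to the current $x$. We maintain disjoint *active* sets $S$, each with a level $m_S$, and the following invariants.

- **(i)** On $E_S$, the vector $x$ is a non-negative combination of states of $S$ of total weight $m_S\ge y(\delta(S))$.
- **(ii)** The recorded intervals of a client $v$ partition $(m_S,1]$ if $v$ lies in an active set $S$, and $(\lambda_v,1]$ otherwise.
- **(iii)** All active sets and all recorded sets are tight.

Initially, the maximal sets $M(v)$ are active with level $1$. Take an active set $S$ and let $p=y(\delta(S))$.

*Case 1: $p<m_S$ and $S=M(u)$ for some $u$.* The states that are not closed have weight at most $p$, so the combination contains a closed state $\omega$. Subtract $w\omega$ from $x$. Here $w$ is maximal such that it exceeds neither the weight of $\omega$ nor $m_S-p$, and such that $y(\delta(Z))\ge p$ remains true whenever $u\in Z\subseteq S$. Since $S=M(u)$, we have $w>0$. Record a layer with set $S$, interval $(m_S-w,m_S]$ and the tours of $\omega$. Then lower $m_S$ by $w$.

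After the subtraction, submodularity and posimodularity give, for every $Z\subseteq C$,
$$y(\delta(Z))\ge y(\delta(Z\cup S))\ \text{ if }u\in Z,\qquad y(\delta(Z))\ge y(\delta(Z\setminus S))\ \text{ if }u\notin Z.$$
The cuts on the right contain no edge inside $S$, so their values have not changed. Therefore $\lambda_u$ and all $\lambda_v$ with $v\notin S$ are unchanged.

Every other active or recorded set is disjoint from $S$ or contains $S$, so its cut value is unchanged. If its center lies in $S$, this value equals $p$, and $u$ is also a center. Hence the invariants are preserved.

*Case 2: otherwise.* Replace $S$ by the maximal sets among the $M(v)$ with $v\in S$ and $\lambda_v<m_S$. These are proper subsets of $S$. They inherit the level $m_S$ and the restricted states. Every client of $S$ outside them has $m_S\le\lambda_v\le p\le m_S$, so (ii) is preserved.

The sets that are ever active form a laminar family, so there are at most $2n$ of them. For a fixed $S$, each step of Case 1 removes a state, reaches $m_S=p$, or rules out $M(u)=S$ for good. Thus there are polynomially many steps. The number $w$ is found by minimum cut computations, and each step multiplies a common denominator by a polynomially bounded integer.

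When no active set is left, we have a layered solution. Each step has lowered $\mathrm{length}(x)$ by at least $w_\ell c(\mathcal T_\ell)$, which gives the bound on the value. ∎

*Proof of Proposition 9.* We search for a consistent $x\in[0,2]^{E(G)}$ of length at most a given budget, using the ellipsoid method [18].

Given $x$, compute the maximal sets $S=M(v)$. They satisfy $g(S)\le y(\delta(S))<1$, so $G[S]$ has treewidth at most $k$. Any linear function can thus be optimized over the states of $S$ by dynamic programming, in time $k^{O(k)}$ times a polynomial. For each bag, the table stores the degree parities, the partition into components, and which components already have a depot edge or an edge leaving $S$.

By the equivalence of optimization and separation, we obtain either the required convex combination or a violated inequality of polynomial encoding length that holds for all states of $S$. Every such inequality holds for an optimal state of $C$. Hence the search succeeds for every budget of at least $\mathrm{OPT}(G)$. Binary search gives a consistent $x$ of length at most $\mathrm{OPT}(G)$, and we apply Lemma 10 and Theorem 4. ∎

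*Proof of Theorem 2.* Let $G$ contain all direct edges, with lengths $c$, and all depot edges. Then $\mathrm{OPT}(G)=\mathrm{OPT}\ge|C|$. Choose any depot $r$ and set $g_v=\varepsilon/W$. A set with $g(S)<1$ has fewer than $W/\varepsilon$ vertices. Proposition 9 gives cost at most $\alpha(1+2\varepsilon)\mathrm{OPT}$, and we take a sufficiently small constant $\varepsilon$. ∎

## 4 A Better-than-3/2 Approximation for General Metrics

For a client set $X$, let $\mathrm{OPT}(X)$ be the optimal cost of serving $X$ from $D$, and let $\mathrm{mst}(X)$ be the cost of a minimum spanning tree on $X$. A set is *$s$-separated* if its pairwise distances are at least $s$. Shortcutting a doubled tree shows that an $s$-separated subset of $X$ has at most $\max\{1,2\,\mathrm{mst}(X)/s\}$ points. We write $B(v,a)$ for the closed ball of radius $a$ around $v$.

We first allow an additive error.

**Proposition 11.** *Let $\gamma\le1/4$ be fixed, with $1/\gamma$ a positive integer, and let $\mu=\mathrm{mst}(C)$. In quasi-polynomial time we can compute a feasible solution of cost at most $\alpha\,\mathrm{OPT}+O(\gamma)(\mathrm{OPT}+\mu)$.*

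### 4.1 Description of the Algorithm

The case $\mu=0$ is trivial, so scale the metric such that $\mu=n/\gamma$. Let $C_0$ be a maximal $1$-separated subset of $C$. All other clients are attached to $C_0$ by doubled edges, at a total cost of at most $2\gamma\mu$. Set
$$L=\lceil\log_2\mu\rceil+1,\qquad R=(L+2)^{1/\gamma},\qquad K=80RL/\gamma.$$

**Splitting off pieces.** We perform rounds $i=0,\dots,L-1$, and write $t=2^i$. A client $v\in C_i$ is *dense* if $\mathrm{mst}(C_i\cap B(v,t))>Kt$. Let $N$ be a maximal set of dense clients with pairwise distances above $4t$, and choose a radius $\rho\in[5t,5Rt]$.

The *skeleton* is a spanning forest of the graph on $N$ that joins points at distance at most $3\rho$. Each of its trees defines a *piece*, which consists of the clients of $C_i$ within distance $\rho$ of the vertices of that tree. Different pieces of a round are more than $\rho$ apart. We obtain $C_{i+1}$ from $C_i$ by removing all clients of the pieces, except for those in $N$.

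A piece $U$ becomes an instance with the depots $D$ and a new depot $r$. We join $r$ to every client of $U$ by an edge of cost
$$\rho_U=\max\Big\{t,\max_{v\in U}c(v,N)\Big\}\le\rho,$$
and take the metric closure. Let $\mathrm{OPT}^+(U)$ be the optimum of this instance.

A round has only $O(n^2)$ different outcomes as $\rho$ varies. The algorithm tries all $n^{O(L)}$ sequences of outcomes.

**Combining solutions.** We solve all pieces and the instance $C_L$ as described in Section 4.3. Then we go through the rounds backwards. Given a solution for $C_{i+1}$, add the solutions of the pieces of round $i$, and redirect each edge $vr$ to the point of $N$ nearest to $v$.

As $r$ had even degree, every skeleton tree contains an even number of odd-degree vertices. We correct them by a join in the skeleton. Since $N\subseteq C_{i+1}$ is already connected to depots, the result is feasible for $C_i$.

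### 4.2 Analysis of the Splitting

For the analysis, embed the metric isometrically in $\ell_\infty^n$ and draw edges as straight segments.

**Lemma 12.** *In every round, $|N|Kt\le2\mu$. Hence $8\rho|N|\le\gamma\mu/L$, and all skeletons together cost at most $\gamma\mu$.*

*Proof.* Take a closed curve of length at most $2\mu$ through $C$. For $v\in N$, shortcut it to $C_i\cap B(v,t)$. Each shortcut has length at most $2t$. The part of the curve that it replaces either stays in $B(v,2t)$ or has length at least $2t$ inside this ball. So the curve has length more than $Kt$ inside $B(v,2t)$. These balls are disjoint, which proves the first claim. The others follow because $\rho\le5Rt$ and a skeleton costs at most $3\rho|N|$. ∎

**Lemma 13.** *For some choice of the radii,*
$$\mathrm{OPT}(C_L)+\sum_{U\text{ piece}}\mathrm{OPT}^+(U)\le\mathrm{OPT}+O(\gamma)(\mathrm{OPT}+\mu).$$

*Proof.* Consider round $i$ and optimal tours for $C_i$, of total cost $O_i$. Let $\varphi(\rho)$ be their length within distance $\rho$ of $N$. Let $\nu(\rho)$ be the number of times they cross the level set at distance exactly $\rho$ from $N$. For almost all $\rho$, this number is finite and $\varphi'(\rho)\ge\nu(\rho)$. We claim that some such $\rho\in[5t,5Rt]$ satisfies
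$$\rho\,\nu(\rho)\le\gamma\big(\varphi(\rho)+O_i/L\big).\tag2$$
This is clear if $O_i=0$. Otherwise, if (2) always failed, $\varphi+O_i/L$ would grow by a factor of at least $R^\gamma=L+2$ on this interval. This is impossible, since $0\le\varphi\le O_i$. Fix such a $\rho$ and write $\varphi_i=\varphi(\rho)$.

Call the union of the balls of radius $\rho$ around the vertices of a skeleton tree a *region*. Regions are disjoint. Cut the tours at their boundaries.

The parts inside the regions are whole tours and paths. Shortcut each path to its clients, if it has any, and close it through $r$. This shows that the pieces of the round have total optimum at most $\varphi_i+\rho\nu(\rho)$.

For $C_{i+1}$, take the parts outside the regions and join each cut point to its nearest point of $N$. Add the skeleton. Each region has an even number of cut points, so a join in the skeleton corrects all parities. In every region that contains a depot, join one such depot to $N$ by a doubled edge. Following the original tours, and crossing regions along the skeleton, we reach a depot from every client of $C_{i+1}$. Thus
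$$O_{i+1}\le O_i-\varphi_i+\rho\nu(\rho)+8\rho|N|\le O_i-(1-\gamma)\varphi_i+\tfrac\gamma L(O_i+\mu).$$

In particular, $O_i+\mu\le2(O_0+\mu)$ for all $i$. Summing over the rounds gives
$$O_L+(1-\gamma)\sum_i\varphi_i\le O_0+2\gamma(O_0+\mu).$$
By (2), all pieces have total optimum at most $(1+\gamma)\sum_i\varphi_i+2\gamma(O_0+\mu)$. Since $O_0\le\mathrm{OPT}$, the lemma follows. ∎

### 4.3 Solving the Pieces

A set $X$ is *$\kappa$-sparse up to radius $a_0$* if, for all $v\in X$, $a\le a_0$ and $s>0$, every $s$-separated subset of $X\cap B(v,a)$ has at most $\max\{1,\kappa a/s\}$ points. Subsets inherit this property.

After round $i$, a point of $N$ has no other point of $C_{i+1}$ within distance $2^i$, and no other point of $C_{i+1}$ was dense. Rounding radii up to powers of two, we see that a piece of round $i$ is $4K$-sparse up to radius $t/2$. Likewise, $C_L$ is $4K$-sparse at all radii.

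For a piece $U$, let $h=\max\{0,\lfloor\log_2(\gamma t)\rfloor\}$. For $U=C_L$, let $h=L$. Choose nets $U=Z_0\supseteq\dots\supseteq Z_h$, where $Z_j$ is a maximal $2^j$-separated subset of $Z_{j-1}$ in the original metric. The routing graph $G_U$ joins

- for each $j<h$, all pairs of $Z_j$ at distance at most $2^{j+1}/\gamma$, by *edges of level $j$*;
- all pairs of $Z_h$.

Each of these pairs gets a direct edge of length $c(uv)$ and a depot edge. Each client gets a depot loop. For a piece, we also set
$$\zeta=\frac{\gamma^2}{RL^2},\qquad g_v=\zeta\sum_{j:\,v\in Z_j}2^{j-h}.$$
The next two lemmas are proved in Appendix A.

**Lemma 14.** *For every piece, $\mathrm{OPT}(G_U)\le(1+O(\gamma))\mathrm{OPT}^+(U)$. Likewise, $\mathrm{OPT}(G_{C_L})\le(1+O(\gamma))\mathrm{OPT}(C_L)$. Moreover, the sum of $\rho_U\,g(U)$ over all pieces is at most $20\gamma\mu$.*

**Lemma 15.** *The graph $G_{C_L}$ has treewidth $(\log n)^{O(1/\gamma)}$. So does $G_U[S]$ for every piece $U$ and every $S\subseteq U$ with $g(S)<1$.*

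*Proof of Proposition 11.* By Lemma 15, Proposition 9 applies to every piece in quasi-polynomial time. The dynamic program from its proof also finds an optimal state of $C_L$. Lemmas 12, 13 and 14 give the bound on the combined solution. ∎

### 4.4 Removing the Additive Error

We use the prize-collecting clustering theorem of Bateni, Hajiaghayi and Marx [5], in the form given in [4].

**Proposition 16** (see [4, 5]). *Given a graph with non-negative edge costs and vertex weights $\pi\ge0$, one can compute in polynomial time a forest $Y$ of cost at most $2\sum_v\pi_v$ with the following property. For every subgraph $H$, there is a vertex set $X$ with $\pi(X)\le c(H)$ such that any two vertices outside $X$ that are connected in $H$ are also connected in $Y$.*

*Proof of Theorem 1.* Let $F_0$ be a cheapest spanning forest with a depot in each tree, so $c(F_0)\le\mathrm{OPT}$. Contract each tree, give it a weight of $1/\varepsilon$ times its cost, and apply Proposition 16. The components of $F_0\cup Y$ partition the clients into sets $P_1,P_2,\dots$ with
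$$\sum_j\mathrm{mst}(P_j)\le2(1+2/\varepsilon)\,\mathrm{OPT}.$$

Let $H$ be an optimal solution. The trees in $X$ have total cost at most $\varepsilon\,\mathrm{OPT}$. Serve their clients by doubling these trees, and shortcut them out of the optimal tours. Each remaining tour has all its clients in a single set $P_j$. Hence
$$\sum_j\mathrm{OPT}(P_j)\le(1+2\varepsilon)\mathrm{OPT}.$$

Apply Proposition 11 with $\gamma=\varepsilon^2$ to every $P_j$, and return the union of the solutions. Its cost is at most $(\alpha+O(\varepsilon))\mathrm{OPT}$. For a sufficiently small constant $\varepsilon$, this is at most $(\frac32-10^{-111})\mathrm{OPT}$. ∎

## Acknowledgment of Usage of AI

This paper and its proofs were produced by an AI model. They have not been independently verified.

## A Proofs from Section 4

*Proof of Lemma 14.* An optimal solution consists of cyclic sequences of clients. Each step from $u$ to $v$ either is direct or passes through a depot, and each sequence has a step of the second kind. A step costs at least $c(uv)$, unless it passes through the new depot $r$, in which case it costs at least $2t$.

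For such a step, let $j\ge0$ be minimal with $c(uv)\le2^j/\gamma$ or $j=h$. Move from $u$ and from $v$ to nearest points of $Z_1,\dots,Z_j$ in turn. These two paths lie in $G_U$, and each has length below $2^{j+1}$. Their ends are equal or adjacent in $G_U$, because $2^j/\gamma+2^{j+2}\le2^{j+1}/\gamma$. Join the ends by a depot edge if the step passes through a depot, and directly otherwise.

The additional cost is zero if $j=0$, and $O(2^j)$ otherwise. In the latter case $2^j\le2\gamma c(uv)$, and in a piece also $2^j\le\gamma t$. So each step grows by a factor of $1+O(\gamma)$. Removing pairs of copies from edges used more than twice yields a state of $U$.

For the last claim, fix a round that has pieces. They are more than $\rho\ge2^h$ apart, so the union of their nets $Z_j$ is $2^j$-separated. Since $2^j\le t\le\mu$ by Lemma 12, this union has at most $2\mu/2^j$ points. Using $2^h\ge\gamma t/2$ and $h+1\le L$, the round contributes at most
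$$5Rt\cdot\zeta\,2^{-h}\cdot L\cdot2\mu\le20\gamma\mu/L.\qquad∎$$

*Proof of Lemma 15.* Let $\kappa=4K+8/\zeta$. We first reduce to sets $P$ that avoid $Z_h$ and are $\kappa$-sparse at all radii. For $C_L$, it suffices to delete the single point of $Z_h$.

In a piece, $g(S)<1$ means $\sum_j|S\cap Z_j|\,2^j<2^h/\zeta$. Delete the fewer than $1/\zeta$ points of $S\cap Z_h$, and let $P$ be a component of the remaining graph. Root a spanning tree of $P$ and charge each edge to its child. An edge of level $j$ is charged to a point of $Z_j$, so
$$\mathrm{mst}(P)\le\frac{2^{h+1}}{\gamma\zeta}\le\frac{2t}\zeta.$$
This gives $\kappa$-sparsity at all radii above $t/2$. For smaller radii it is inherited from $U$.

Now let $P'\subseteq P$ have $m>4\kappa$ points. We construct a small separator of $G_U[P']$. Let $B(v,a)$, with $v\in P'$, be a smallest ball containing at least $m/(4\kappa)$ points of $P'$. By sparsity, $P'\cap B(v,2a)$ is covered by at most $2\kappa$ open balls of radius $a$ centered in $P'$. Each contains fewer than $m/(4\kappa)$ points, so $B(v,2a)$ contains at most $m/2$ points of $P'$.

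Draw $b$ uniformly from $[a,2a]$. For every $j<h$, delete all $u\in P'\cap Z_j$ with
$$b-2^{j+1}/\gamma<c(uv)\le b.$$
Afterwards no edge leaves $B(v,b)$. For each $j$, the expected number of deleted points is at most
$$\max\Big\{1,\frac{2\kappa a}{2^j}\Big\}\cdot\min\Big\{1,\frac{2^{j+1}}{\gamma a}\Big\}\le\frac{4\kappa}\gamma.$$

Hence some set of at most $4\kappa L/\gamma$ vertices splits $P'$ into parts with at most $(1-\frac1{4\kappa})m$ points each. Applying this recursively, to depth $O(\kappa\log n)$, gives treewidth $O(\kappa^2L\log n/\gamma)$. Adding back the points of $Z_h$ leaves the bound at $(\log n)^{O(1/\gamma)}$. ∎
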